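\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{lemma}{Lemma}
\newtheorem{thm}{Theorem}
\newtheorem{fact}{Fact}

\newcommand{\re}{\mathord{\upharpoonright}}
\newcommand{\seq}{\subseteq}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\HF}{\mathrm{HF}}
\newcommand{\pf}{\noindent PROOF: }
\newcommand{\done}{\hspace{.25in}$\Box$\medskip}

\begin{document}
\title{Martin's axiom refutes Galvin's conjecture\\ in higher dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Introduction}

Galvin showed that a Borel coloring of pairs of reals with finitely many
colors is constant on the pairs from some perfect set. Blass ([Bl]) found the
version for $n$-tuples, in which $(n-1)!$ colors may remain, and Louveau,
Shelah and Veli\v{c}kovi\'c ([LSV]) went on to infinite sequences. For
arbitrary colorings two concessions are needed. Bernstein sets rule out
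perfect homogeneous sets, so one asks for a set homeomorphic to the rationals.
And more colors remain, because, as Sierpi\'nski ([Si]) saw, a coloring can
compare the usual ordering with a well-ordering.

To be precise, think of reals as elements of $2^{\omega}$, let $\Delta(x,y)$ be
the first place where $x$ and $y$ differ, and fix a well-ordering $\prec$. List
an $n$-element set lexicographically as $x_0,\ldots,x_{n-1}$. Its {\em type}
records how the numbers $\Delta(x_i,x_{i+1})$ are ordered and how $\prec$ orders
the $x_i$. There are $n!(n-1)!$ types without ties, and all of them occur in
every topological copy of $\Q$. Let $t_n$ be the least $t$ such that every
finite coloring of $[\R]^n$ takes at most $t$ values on the $n$-tuples from
some copy of $\Q$, with $t_n=\infty$ if there is no such $t$. Galvin
conjectured that $t_2=2$. The conjecture in dimension $n$, which is the
analogue of Blass' theorem, says that $t_n=n!(n-1)!$.

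The conjecture for pairs is now a theorem. Raghavan and Todorcevic ([RT1])
derived it from large cardinals, and Inamdar ([In]) proved it in ZFC. In higher
dimensions the size of the continuum matters. Extending an example of
Baumgartner ([Ba]), Raghavan and Todorcevic ([RT2]) showed that
$t_{n+2}=\infty$ if $2^{\aleph_0}\leq\aleph_n$. On the other side, Shelah
([Sh1]) used large cardinals to build a model with a large continuum in which
every $t_n$ is finite, even with uncountable sets in place of copies of $\Q$.
These results leave open whether a small continuum is the only obstacle. Does
the conjecture hold in all dimensions once the continuum is large enough,
perhaps with the help of large cardinals?

We show that it does not. {\em Under Martin's axiom, whatever the value of the
continuum, $t_3>12$ and $t_4=\infty$.} In fact there is a coloring of
quadruples of reals by integers which takes every value on every copy of $\Q$.
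So the conjecture fails in the first dimension in which it could. Martin's
axiom can be forced together with an arbitrarily large continuum, and all large
cardinals above that value survive. Hence no lower bound on the continuum and
no large cardinal hypothesis implies the conjecture for triples, or even the
finiteness of $t_4$.

Only the consequence $\p=2^{\aleph_0}$ of Martin's axiom is used, where $\p$ is
the pseudo-intersection number. We also prove in ZFC that if all the $t_n$ are
finite then $2^{\aleph_0}>\p^{+\omega}$. Thus the relevant measure of the
continuum is its distance from $\p$, rather than from $\aleph_1$.

The idea of a counter which goes up by one when a point is replaced by a nearby
later point comes from [Ba] and [RT2]. There the replaced point can be
recovered from the new tuple, because it lies in a finite set determined by the
other points. That depends on the cardinality being below $\aleph_\omega$. We
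recover only a finite amount of information about the replaced point, by a form
of the almost disjoint coding of Martin and Solovay ([MS]). The coding is
correct only beyond a threshold, which the new tuple does not know, and the
main work is to supply it.

In \S 1 we set up the coding. In \S 2 we state the main theorem and deduce it
from two lemmas, whose proofs occupy \S\S 3 and 4. In \S 5 we treat the
successors of $\p$. The closing remarks deal with uncountable homogeneous sets.

\section{Basic properties of tables and codes}

\noindent {\bf Crowded sets} A set is {\em crowded} if it is nonempty and has
no isolated points. Every copy of $\Q$ is crowded. If a crowded set is split in
two, one of the parts has a crowded subset. There is an injection of $\R$ into
$2^\omega$ which is a homeomorphic embedding both on the rationals and on the
irrationals, so the image of any crowded set has a crowded subset. We may
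therefore work with $2^\omega$. For $s\in 2^{<\omega}$ let $[s]$ be the set of
reals extending $s$.

\medskip

\noindent {\bf Spread sets} Let $X\seq 2^\omega$ be well-ordered by $\prec$.
The words {\em above} and {\em below} refer to $\prec$, while {\em left} and
{\em right} refer to the lexicographic ordering. We write $A\prec B$ if every
point of $A$ is below every point of $B$. A {\em piece} of $Y\seq X$ is a
nonempty set of the form $Y\cap[s]$. Call a nonempty $Y$ {\em spread} if for
every $y\in Y$ each piece of $Y$ has a point above $y$. A spread set is
crowded, and each of its points can be replaced by an arbitrarily close point
of the set lying above any given finite subset of it.

\begin{fact}
Every crowded $Z\seq X$ has a spread subset.
\end{fact}

\pf Choose a nonempty relatively open $Y\seq Z$ for which the initial segment
of $X$ generated by $Y$ is as short as possible. Then every nonempty relatively
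open subset of $Y$ is cofinal in $Y$. Moreover $Y$ has no largest element,
since removing it would leave a nonempty open set generating a shorter segment.
\done

A {\em transversal} of pairwise disjoint pieces is a set consisting of one
point from each. If $U$ and $V$ are disjoint pieces then $\Delta(u,v)$ is the
same for all $u\in U$ and $v\in V$, and it is smaller than $\Delta(u,u')$ for
distinct $u,u'\in U$.

\medskip

\noindent {\bf Tables} Let $\HF$ be the set of hereditarily finite sets. A
{\em table} of {\em depth} $d$ is a function $T$ from the $\{0,1\}$-sequences
of length $d$ into $\HF$. For a real $x$ we write $T(x)$ for $T(x\re d)$. A
table is itself in $\HF$, and $T(x)$ has smaller rank than $T$. We use $\p$
only through the following theorem of Bell.

\begin{thm}[{[Be]}]
For every $\sigma$-centered poset and every family of fewer than $\p$ dense
subsets of it there is a filter meeting all sets in the family.
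\end{thm}

\begin{fact}
Let $S\seq 2^\omega$ have size less than $\p$ and let
$\phi:S\times\omega\to\HF$. Then there are tables $T_M$, for $M<\omega$, such
that for each $x\in S$ we have $T_M(x)=\phi(x,M)$ for all but finitely many
$M$. If $\phi(x,M)$ does not depend on $M$, then $T_M$ can be taken to have
depth at most $M$.
\end{fact}

\pf A condition is a finite sequence of tables together with a finite set
$F\seq S$. An extension may lengthen the sequence and enlarge the set, but each
new table $T_M$ must satisfy $T_M(x)=\phi(x,M)$ for all $x$ in the old set $F$.
There are countably many sequences, so the poset is $\sigma$-centered. Any
point of $S$ can be added to $F$. The sequence can always be lengthened, since
a table can take prescribed values at finitely many reals. Now apply Theorem~1.

For the last statement, replace $T_M$ by $T_i$, where $i\leq M$ is largest such
that $T_i$ has depth at most $M$. If there is no such $i$, use any table of
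depth $0$. Since $i$ tends to infinity with $M$, this works. \done

\noindent {\bf Codes} A {\em code} is a nonempty finite sequence of tables. If
$S$ is a code and $x$ a real, $S(x)$ denotes the value at $x$ of the last table
of $S$. It has smaller rank than $S$.

From now until the end of \S 4 let $X\seq 2^\omega$ have size at most $\p$, and
let $\prec$ be a well-ordering of $X$ in which every point has fewer than $\p$
predecessors. By recursion along $\prec$ we attach to each $y\in X$ an infinite
sequence of tables, and we write $y[M]$ for the code formed by its first $M+1$
terms. By Fact~2, applied with $\phi(x,M)=x[M]$, we can arrange that whenever
$x\prec y$,
\begin{equation}\label{code}
y[M](x)=x[M]\qquad\mbox{for all sufficiently large }M.
\end{equation}
The {\em threshold} $m(x,y)$ is the least $k$ such that the equality in
(\ref{code}) holds for all $M\geq k$. We also write $m(A)$ for $m(x,y)$ when
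$A=\{x,y\}$ and $x\prec y$.

Call a spread set $Y$ {\em bounded} if there are disjoint pieces $U,V$ of $Y$
and $y_0\in Y$ such that $m$ is bounded on the transversals of $U,V$ lying
above $y_0$. Otherwise call $Y$ {\em unbounded}. Note that a transversal may
have its lower point in either piece.

\section{The main theorem}

\begin{thm}
Let $X$ be a set of reals of size at most $\p$.
\begin{enumerate}
\item[(a)] There is a finite coloring of $[X]^3$ which takes at least $13$
values on $[Z]^3$ for every crowded $Z\seq X$.
\item[(b)] There is $c:[X]^4\to\omega$ which takes every value on $[Z]^4$ for
every crowded $Z\seq X$.
\end{enumerate}
In particular, if $\p=2^{\aleph_0}$ then $t_3>12$ and $t_4=\infty$.
\end{thm}

We need one counter for bounded sets and another for unbounded ones.

\begin{lemma}
There is $c_3:[X]^3\to\omega$ with the following property. Every bounded spread
set has disjoint pieces $U,V$ such that $c_3$ takes all sufficiently large
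values on the triples with two points in $U$ and one in $V$.
\end{lemma}

\begin{lemma}
There is $c_4:[X]^4\to\omega$ with the following property. Every unbounded
spread set has disjoint pieces $V,W$ such that $c_4$ takes all sufficiently
large values on the quadruples with two points in $V$ and two in $W$.
\end{lemma}

We now deduce the theorem. By Fact~1 it is enough to consider a spread set $Y$.
Fix $\pi:\omega\to\omega$ taking every value infinitely often.

For (b), let $Q$ be a quadruple and look at the first place where its members
do not all agree. If this divides $Q$ into two pairs, put $c(Q)=\pi(c_4(Q))$.
Otherwise put $c(Q)=\pi(c_3(T))$, where $T$ consists of the three lowest points
of $Q$. If $Y$ is unbounded, Lemma~2 shows that $c$ takes every value on
$[Y]^4$. If $Y$ is bounded, add to each triple given by Lemma~1 a point of $U$
above it. The resulting quadruples divide into three points and one, so again
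$c$ takes every value. Replacing $c$ by its residue modulo any given number
shows that $t_4=\infty$ when $X$ is the set of all reals.

For (a), let $D(T)$ be the largest value of $\Delta$ on a triple $T$, and let
$T^-$ be the pair of its two lowest points. The color of $T$ records three
things: the type of $T$, the residue of $c_3(T)$ modulo $13$, and whether
$D(T)\geq m(T^-)$. If $Y$ is bounded, all $13$ residues occur by Lemma~1.

Suppose $Y$ is unbounded. All $12$ types occur in $Y$: take two disjoint
pieces, take two disjoint pieces inside the left one or inside the right one,
and pick points from the three resulting pieces in any desired order. So it
suffices to find two triples with the same type and different colors.

Take disjoint pieces $U,V$, and disjoint pieces $U_0,U_1,U_2$ inside $U$,
listed from left to right. Let $d$ bound the values of $\Delta$ between
different $U_i$. Choose $x\in U_1$ and $y\in V$ with $m(\{x,y\})>d$. Choose
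$w\in U$ above $x$ and $y$ with $\Delta(x,w)\geq m(\{x,y\})$. Finally choose
$w'\in U_0\cup U_2$ above $x$ and $y$, on the same side of $x$ as $w$. The
triples $T=\{x,y,w\}$ and $T'=\{x,y,w'\}$ have the same type and the same two
lowest points, but
$$
D(T')\leq d<m(\{x,y\})\leq D(T).
$$
Their colors are therefore different. It remains to prove the two lemmas.

\section{Proof of Lemma 1}

For $S\in\HF$ and reals $u,v$ define $\ell(S,u,v)$ by recursion on the rank of
$S$. If $S$ is not a code let $\ell(S,u,v)=0$. Otherwise let
$$
\ell(S,u,v)=1+\ell(S(u),v,u).
$$
The computation evaluates only finitely many tables. So for fixed $S$ the value
does not change when $u$ and $v$ are replaced by sufficiently close reals. For
a triple $T$ with $T^-=\{x,y\}$ and $x\prec y$, put
$$
c_3(T)=\ell(x[M],y,x),\qquad\mbox{where }M=D(T).
$$

Let $Y$ be a bounded spread set, and let $U,V,y_0$ and $M_0$ be such that
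$m\leq M_0$ on all transversals of $U,V$ above $y_0$. Since $U$ is crowded, it
contains disjoint pieces $U'$ and $U''$ between which $\Delta$ has some value
$M\geq M_0$. For a transversal $\{x,y\}$ of $U',V$ above $y_0$, with $x\prec y$,
write
$$
e(x,y)=\ell(x[M],y,x).
$$
Here $x$ may belong to either piece. If $w\in U''$ is above $y$, the triple
$\{x,y,w\}$ has two points in $U$ and one in $V$, and $c_3$ gives it the value
$e(x,y)$. So it suffices to show that if $v$ is a value of $e$ then so is $v+1$.

Let $v=e(x,y)$. Choose $x'$ above $y$, in the same one of the pieces $U',V$ as
$x$, and so close to $x$ that $\ell(y[M],x',y)=\ell(y[M],x,y)$. Since
$M\geq m(x,y)$ we have $y[M](x)=x[M]$, and hence
$$
e(y,x')=\ell(y[M],x,y)=1+\ell(x[M],y,x)=v+1.
$$
This proves Lemma~1. \done

\section{Proof of Lemma 2}

This time no single level $M$ lies beyond all the relevant thresholds. We let
two pairs take turns. The threshold of the newer pair serves as the level at
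which the older pair is decoded.

The {\em key} of a pair $R=\{x_0,x_1\}\seq X$, with $x_0\prec x_1$, is the code
$$
K_R=x_0[m(R)].
$$
We first describe an operation which recovers one key from another. Let
$S\in\HF$ and let $P$ be a pair of reals. Suppose that $S$ is a code and that
the points of $P$ can be named $p,q$ in such a way that $S_p=S(p)$ and
$S_q=S(q)$ are codes of the same length $M+1$ and
$$
S_q(p)=S_p.
$$
This equation makes the rank of $S_p$ smaller than that of $S_q$, so at most
one naming works. Let $k\leq M$ be least such that
$$
(S_q\re(j+1))(p)=S_p\re(j+1)\qquad\mbox{whenever }k\leq j\leq M,
$$
and put $S*P=S_p\re(k+1)$. In all other cases $S*P$ is undefined. When it is
defined, $S*P$ has smaller rank than $S$.

Let $R$ and $A$ be pairs from $X$ with $R\prec A$, and let $y$ be the lower
point of $A$. Say that $A$ {\em reads} $R$ if $m(A)\geq m(R)$ and
$m(A)\geq m(x,y)$ for both $x\in R$.

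\begin{lemma}
If $A$ reads $R$ then $K_A*R=K_R$.
\end{lemma}

\pf Let $R=\{x_0,x_1\}$ with $x_0\prec x_1$, and let $M=m(A)$, so that
$K_A=y[M]$. Since $M\geq m(x_i,y)$ we have $K_A(x_i)=x_i[M]$ for $i=0,1$. Since
$M\geq m(R)$ we have $x_1[M](x_0)=x_0[M]$. So the operation is defined, with
$p=x_0$ and $q=x_1$. The equation $x_1[j](x_0)=x_0[j]$ holds for all
$j\geq m(R)$, and it fails for $j=m(R)-1$ if $m(R)>0$. Hence $k=m(R)$ and the
result is $x_0[m(R)]$. \done

Next we show that suitable pairs can always be read.

\begin{lemma}
Let $Y$ be an unbounded spread set. Then there are $y_0\in Y$, disjoint pieces
$V,W$, and pieces $V_0,V_1\seq V$ and $W_0,W_1\seq W$ with the following
property. If $i<2$, if $R$ is a transversal of $V_i,W_i$ above $y_0$, and if
$V'\seq V_{1-i}$ and $W'\seq W_{1-i}$ are pieces, then some transversal of
$V',W'$ reads $R$.
\end{lemma}

\pf Say that $y\in Y$ is {\em late} on a piece if $m(y,z)$ is unbounded as $z$
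ranges over the points of that piece above $y$. There are two cases.

Suppose first that there are disjoint pieces $V,W$ such that, for all pieces
$V'\seq V$ and $W'\seq W$, the points of $V'$ which are late on $W'$ are
cofinal in $Y$. Put $V_0=V_1=V$ and $W_0=W_1=W$, and let $y_0$ be arbitrary.
Given $R$, $V'$ and $W'$, choose $y\in V'$ above $R$ and late on $W'$. Then
choose $z\in W'$ above $y$ such that $m(y,z)$ exceeds $m(R)$ and both numbers
$m(x,y)$ for $x\in R$. The pair $\{y,z\}$ reads $R$.

Now suppose there are no such pieces. Then any two disjoint pieces can be
shrunk so that, above some point of $Y$, no point of the first is late on the
second. This property persists under further shrinking. Take any disjoint
pieces $V,W$, disjoint pieces $V_0,V_1\seq V$, and disjoint pieces
$W_0,W_1\seq W$. Shrink the last four pieces once for each ordered pair of
them. We obtain $y_0$ such that no point above $y_0$ in one of the four pieces
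is late on another of them.

Given $R$, $V'$ and $W'$, there is then a number $M_0\geq m(R)$ such that
$m(x,y)\leq M_0$ for all $x\in R$ and all $y\in V'\cup W'$ above $R$. Since $Y$
is unbounded, there is a transversal $A$ of $V',W'$ above $R$ with
$m(A)\geq M_0$. Whichever of its points is the lower one, $A$ reads $R$. \done

\noindent PROOF OF LEMMA 2: For $S\in\HF$ and pairs of reals $P,A$ define
$L(S,P,A)$ by recursion on the rank of $S$. If $S*P$ is undefined let
$L(S,P,A)=0$. Otherwise let
$$
L(S,P,A)=1+L(S*P,A,P).
$$
As before, only finitely many tables are evaluated. So for fixed $S$ the value
does not change when the points of $P$ and $A$ are replaced by sufficiently
close reals. Write a quadruple from $X$ as $R\cup P$, where $R\prec P$ are
pairs, and put
$$
c_4(R\cup P)=L(K_R,P,R).
$$

Let $Y$ be an unbounded spread set and take $y_0$ and the pieces given by
Lemma~4. Call $R\cup P$ {\em suitable} if it lies above $y_0$, if $R\prec P$,
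and if for some $i<2$ the pair $R$ is a transversal of $V_i,W_i$ and $P$ is a
transversal of $V_{1-i},W_{1-i}$. Suitable quadruples exist, and they have two
points in $V$ and two in $W$. It suffices to show that if $v$ is the value of
$c_4$ at a suitable quadruple then so is $v+1$.

Let $v=L(K_R,P,R)$, where $R\cup P$ is suitable. Choose pieces
$V'\seq V_{1-i}$ and $W'\seq W_{1-i}$ around the points of $P$, so small that
$L(K_R,A,R)=v$ for every transversal $A$ of $V',W'$. By Lemma~4 one such $A$
reads $R$. By Lemma~3,
$$
L(K_A,R,A)=1+L(K_R,A,R)=v+1.
$$
Finally choose a transversal $P'$ of $V_i,W_i$ above $A$, so close to $R$ that
$L(K_A,P',A)=L(K_A,R,A)$. Then $A\cup P'$ is suitable and
$c_4(A\cup P')=v+1$. This completes the proofs of Lemma~2 and Theorem~2. \done

\section{The successors of $\p$}

A variant of the argument works finitely many cardinals beyond $\p$, at the
price of a higher dimension.

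\begin{thm}
Let $r<\omega$ and let $X$ be a set of reals of size at most $\p^{+r}$. Then
there is $c:[X]^{3r+7}\to\omega$ which takes every value on $[Z]^{3r+7}$ for
every crowded $Z\seq X$.
\end{thm}

Consequently, if all the $t_n$ are finite then $2^{\aleph_0}\geq\p^{+\omega}$,
and the inequality is strict by K\"onig's theorem.

Let $\prec$ be a well-ordering of $X$ of type $|X|$, and put $a=r+3$. To apply
a table to a finite set of reals, list the set from left to right and
interleave its members into a single real. The value is unchanged when each
member is replaced by a sufficiently close real. The first lemma is a form of
Kuratowski's characterization of the alephs ([Ku]), which also underlies [RT2].

\begin{lemma}
To each $K\in[X]^{r+1}$ one can assign a set $S(K)$ of fewer than $\p$ points,
all below $\max K$, so that the following holds. Given more than $r$ pairwise
disjoint nonempty finite subsets of $X$, there is a set $K$ consisting of one
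point from each of $r+1$ of them such that the remaining ones are contained in
$S(K)$.
\end{lemma}

\pf We use induction on $r$. Let $X_z$ be the set of points below $z$. If $r=0$
put $S(\{z\})=X_z$, and let $K$ consist of the largest point in the given sets.
If $r>0$ then $|X_z|\leq\p^{+(r-1)}$. So $X_z$, with a well-ordering of its
own, carries an assignment $S_z$ as in the lemma. Put
$S(K)=S_z(K\setminus\{z\})$, where $z=\max K$. Given the finite sets, let $z$
be their largest point, discard the set containing $z$, and apply the property
of $S_z$ to the others. \done

The next lemma provides a substitute for the thresholds of \S 4.

\begin{lemma}
There is $\mu:[X]^a\to\omega$ with the following property. If $Y$ is spread and
$y_0\in Y$, then $\mu$ is unbounded on the transversals above $y_0$ of any $a$
pairwise disjoint pieces of $Y$.
\end{lemma}

\pf For a pair $D\seq X$ let $\sigma(D)$ be $1$ if its left point is its lower
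point, and $0$ otherwise. For $K\in[X]^{r+1}$ use Fact~2 to choose tables
$H^K_M$ of depth at most $M$ such that for each pair $D\seq S(K)$ we have
$H^K_M(D)=\sigma(D)$ for all large $M$. Let $\mu_K(D)$ be the least number from
which on this holds. Let $\mu(A)$ be the largest of the numbers
$\mu_K(A\setminus K)$, where $K\in[A]^{r+1}$ and $A\setminus K\seq S(K)$, or
$0$ if there is no such $K$.

Let pieces $U_1,\ldots,U_a$ and a number $M$ be given. Shrink the pieces so
that within each of them all points have the same first $M$ digits. Choose
$x_i,x_i'\in U_i$ with
$$
y_0\prec x_1\prec\cdots\prec x_a\prec x_1'\prec\cdots\prec x_a'.
$$
Apply Lemma~5 to the sets $\{x_i,x_i'\}$. We get $K$, and two indices $i<j$ not
used by $K$, such that the pairs $D=\{x_i,x_j\}$ and $D'=\{x_i',x_j\}$ are
contained in $S(K)$. Now $H^K_M(D)=H^K_M(D')$, while
$\sigma(D)\neq\sigma(D')$. So $\mu$ exceeds $M$ at one of the transversals
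$K\cup D$ and $K\cup D'$. \done

\noindent PROOF OF THEOREM 3: By recursion on $\max R$ we attach to each
$R\in[X]^{r+1+a}$ a table $\tau_R$ with values in $\omega$. Write $R=K\cup A$,
where $|K|=r+1$ and $K\prec A$. If $B$ is an $a$-element subset of
$S(K)\setminus K$, then $\max(K\cup B)=\max K$, so $\tau_{K\cup B}$ is already
defined. By Fact~2 choose tables $T^K_M$, depending only on $K$, such that for
each such $B$
$$
T^K_M(B)=\tau_{K\cup B}\qquad\mbox{for all sufficiently large }M.
$$
To define $\tau_R(P)$, let $\theta=T^K_{\mu(A)}(P)$. If $\theta$ is a table with
values in $\omega$ put $\tau_R(P)=1+\theta(A)$, and otherwise put
$\tau_R(P)=0$. This makes $\tau_R$ a table of the same depth as $T^K_{\mu(A)}$.

A set of size $3r+7=r+1+2a$ can be written uniquely as $R\cup P$ with $|P|=a$
and $R\prec P$. Put $c(R\cup P)=\pi(\tau_R(P))$, with $\pi$ as in \S 2. By
Fact~1 it suffices to show that if $Y$ is spread and $v=\tau_R(P)$ for some
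such $R\cup P\seq Y$, then $v+1$ arises in the same way.

Apply Lemma~5 to the singletons from $R$. This gives $K\in[R]^{r+1}$ such that
$B=R\setminus K$ is contained in $S(K)$. Choose $M_0$ such that
$T^K_M(B)=\tau_R$ for all $M\geq M_0$. By Lemma~6 there is an $a$-element set
$A\seq Y$ above $R$ with $\mu(A)\geq M_0$, so close to $P$ that $\tau_R(A)=v$.
Then choose an $a$-element set $P'\seq Y$ above $A$, so close to $B$ that
$T^K_{\mu(A)}(P')=T^K_{\mu(A)}(B)=\tau_R$. We obtain
$$
\tau_{K\cup A}(P')=1+\tau_R(A)=v+1,
$$
as required. \done

\section*{Remarks}

One may ask for uncountable sets instead of copies of $\Q$, as Shelah does in
[Sh1] and, for pairs, in [Sh2]. Todorcevic ([To2]) proved in ZFC that
$\aleph_2\nrightarrow[\aleph_1]^3_{\aleph_0}$, and Todorcevic and Zhang ([TZ])
have recently stepped this up; for instance
$\aleph_3\nrightarrow[\aleph_1]^4_{\aleph_0}$ if $2^{\aleph_0}\geq\aleph_3$.
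Here too there is an obstacle which does not depend on the cardinal being
small, and now triples suffice for infinitely many colors. The proof is an
oscillation argument in the style of [To1].

\begin{thm}
Let $X\seq\omega^\omega$ be well-ordered by eventual domination. Then there is
$c:[X]^3\to\omega$ which takes every value on $[H]^3$ for every uncountable
$H\seq X$. Thus $\mathfrak{b}\nrightarrow[\aleph_1]^3_{\aleph_0}$, where
$\mathfrak{b}$ is the bounding number, and Martin's axiom implies
$2^{\aleph_0}\nrightarrow[\aleph_1]^3_{\aleph_0}$.
\end{thm}

\pf For distinct $x,y\in X$ let $F(x,y)$ be the finite set of all $n$ such that
exactly one of $x(n)<y(n)$ and $x(n+1)<y(n+1)$ holds. For finite sets
$F,F'\seq\omega$ let $o(F,F')$ be the greatest length of a strictly increasing
sequence whose terms are taken alternately from the two sets, starting with
either. If a triple can be written as $\{x,y,z\}$ with
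$\Delta(y,z)>\Delta(x,y)$, then $x$ is uniquely determined, and we give the
triple the color $\pi(o(F(x,y),F(x,z)))$. All other triples get the color $0$.

We may assume that $H$ has order type $\omega_1$ and that its nonempty
relatively open subsets are uncountable. Fix $x\in H$ above a countable dense
subset of $H$. Then every nonempty open subset of $H$ has points both above and
below $x$. Start with any distinct $y,z\in H\setminus\{x\}$ such that
$\Delta(y,z)>\Delta(x,y)$. Replace $y$ by a very close $y'\in H$ which is above
$x$ if $y$ is below $x$, and below $x$ otherwise. The eventual comparison with
$x$ is reversed. So $F(x,y')$ is obtained from $F(x,y)$ by adding a nonempty set
lying beyond $F(x,y)\cup F(x,z)$. Next do the same to $z$, then to $y'$, and so
on. From the second replacement on, every longest alternating sequence ends
with a term taken from the set enlarged last, and the new elements lengthen it
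by exactly one. So $o$ takes all sufficiently large values. \done

We have not determined whether $t_3$ is finite under Martin's axiom when the
continuum is at least $\aleph_2$. Lemma~1 gives infinitely many colors on the
triples from a bounded set, but on an unbounded set our argument for triples
gives only thirteen. We also do not know whether the dimension $3r+7$ in
Theorem~3 can be lowered to $r+4$, which is the value Theorem~2 gives for
$r=0$.

\begin{thebibliography}{RT2}

\bibitem[Ba]{Ba} J.~E. Baumgartner, Partition relations for countable
topological spaces, {\em J. Combin. Theory Ser. A} 43 (1986), 178--195.

\bibitem[Be]{Be} M.~G. Bell, On the combinatorial principle $P(\mathfrak{c})$,
{\em Fund. Math.} 114 (1981), 149--157.

\bibitem[Bl]{Bl} A. Blass, A partition theorem for perfect sets, {\em Proc.
Amer. Math. Soc.} 82 (1981), 271--277.

\bibitem[In]{In} T. Inamdar, A Ramsey theorem for the reals, preprint, 2024.

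\bibitem[Ku]{Ku} K. Kuratowski, Sur une caract\'erisation des alephs, {\em
Fund. Math.} 38 (1951), 14--17.

\bibitem[LSV]{LSV} A. Louveau, S. Shelah and B. Veli\v{c}kovi\'c, Borel
partitions of infinite subtrees of a perfect tree, {\em Ann. Pure Appl. Logic}
63 (1993), 271--281.

\bibitem[MS]{MS} D.~A. Martin and R.~M. Solovay, Internal Cohen extensions,
{\em Ann. Math. Logic} 2 (1970), 143--178.

\bibitem[RT1]{RT1} D. Raghavan and S. Todorcevic, Proof of a conjecture of
Galvin, {\em Forum Math. Pi} 8 (2020), e15.

\bibitem[RT2]{RT2} D. Raghavan and S. Todorcevic, Galvin's problem in higher
dimensions, {\em Proc. Amer. Math. Soc.} 151 (2023).

\bibitem[Sh1]{Sh1} S. Shelah, Strong partition relations below the power set:
consistency; was Sierpi\'nski right? II, in {\em Sets, Graphs and Numbers},
Colloq. Math. Soc. J\'anos Bolyai 60, 1992; arXiv:math/9201244.

\bibitem[Sh2]{Sh2} S. Shelah, Consistency of square bracket partition relation,
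arXiv:2601.02923.

\bibitem[Si]{Si} W. Sierpi\'nski, Sur un probl\`eme de la th\'eorie des
relations, {\em Ann. Scuola Norm. Sup. Pisa} 2 (1933), 285--287.

\bibitem[To1]{To1} S. Todorcevic, Oscillations of real numbers, in {\em Logic
Colloquium '86}, North-Holland, 1988, 325--331.

\bibitem[To2]{To2} S. Todorcevic, Some partitions of three-dimensional
combinatorial cubes, {\em J. Combin. Theory Ser. A} 68 (1994), 410--437.

\bibitem[TZ]{TZ} S. Todorcevic and J. Zhang, Stepping up to higher dimensions,
arXiv:2611.35292.

\end{thebibliography}

\end{document}
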